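# Variational analysis of the Aviles–Giga functional and of the $J_1$-$J_2$-$J_3$ model in dimension three and higher: walls cost no energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the $\Gamma$-limit of the Aviles–Giga functionals in every dimension $d\ge3$. It vanishes on all functions with $|\nabla\varphi|\le1$, so the planar compactness theorem fails in all higher dimensions. The same holds after dividing the energy by $\varepsilon^\alpha$, for every $\alpha<2-D_A\approx0.694$, where $D_A$ is the exponent of the Apollonian packing. At the original scaling we also treat the classical boundary conditions and the $J_1$-$J_2$-$J_3$ spin model on $\mathbb Z^d$. The proofs rest on a density theorem: solutions of $|\nabla v|=1$ of class $W^{2,p}$, $p<3-D_A$, approximate every $1$-Lipschitz function uniformly. For $d=3,4$ we show that this is false when $p=2$.

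## 1. Introduction

Helimagnets and smectic liquid crystals are layered media. Their low-energy states are described by a phase $\varphi$ whose level sets prefer a fixed spacing. Regions with different orientations meet along walls, and the first task of a variational theory is to find the cost of a wall.

Cicalese, Forster and Orlando [9] did this for the frustrated $J_1$-$J_2$-$J_3$ model on the square lattice, near the helimagnet/ferromagnet transition. They proved that chiralities of bounded energy are strongly compact and that a wall costs the cube of its jump. The continuum model behind their analysis is the Aviles–Giga functional
$$AG_\varepsilon(\varphi,\Omega)=\frac12\int_\Omega\frac1\varepsilon\big(1-|\nabla\varphi|^2\big)^2+\varepsilon|\nabla^2\varphi|^2\,dx,\qquad\Omega\subset\mathbb R^d .$$
Aviles and Giga [3] conjectured that, as $\varepsilon\to0$, it selects solutions of the eikonal equation $|\nabla\varphi|=1$ and reduces to the wall energy
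$$\frac16\int_{J_{\nabla\varphi}}|[\nabla\varphi]|^3\,d\mathcal H^{d-1}.\tag{1.1}$$

In the plane, bounded energy implies strong compactness of the gradients [2, 12], and (1.1) is the $\Gamma$-limit at solutions with $\nabla\varphi\in BV$ [2, 4, 10, 16, 21]. Limits of sequences with vanishing energy have gradients that are locally Lipschitz away from isolated vortices [15]. The same is true of planar $W^{2,1}$ solutions [14].

For $d\ge3$, De Lellis [11] showed by an example that one-dimensional transition profiles are not optimal, so that (1.1) is not the limit. Two questions have remained open (see [20, Section 2.2]): are sequences of bounded energy compact, and what is the $\Gamma$-limit?

We answer both. In Theorem 3.2 we prove that **every** $\varphi$ with $|\nabla\varphi|\le1$ is a uniform limit of functions $\varphi_\varepsilon$ with
$$AG_\varepsilon(\varphi_\varepsilon,\Omega)=o(\varepsilon^\alpha),\qquad\text{for any given }\alpha<2-D_A\approx0.694 .$$
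Thus compactness fails, the eikonal equation is lost in the limit, and no wall energy survives. Theorem 3.3 gives the corresponding $\Gamma$-limit for the spin model on $\mathbb Z^d$. Both results come from Theorem 3.1, which provides a dense set of exact solutions without walls.

The idea is easiest to see for $\varphi=0$ and $d=3$. The solution $-\operatorname{dist}(x,\mathbb Z^3)$ has a square wall between any two neighbouring lattice points. Take a disc of radius $r$ at the centre of such a square, and form the double cone over it with vertices at the two points. Inside the double cone, replace the solution by the distance from the boundary circle, plus a constant. The two functions match to first order, because the generators of the cones are characteristics of both. The disc is no longer a wall, and the new Hessian is singular only on two curves, with $\int|\nabla^2v|^p\le Cr^{3-p}$ for $1<p<2$. Lorentz transformations of the graph move this construction to other positions on the wall. An Apollonian packing then removes almost all of the wall, at finite total cost if $3-p>D_A$.

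This geometry comes from the physics of smectics. The double cones are Friedel's focal conic domains [13]. Their Apollonian arrangement, with a heuristic scaling law, is due to Bidaux et al. [5]. Their matching with concentric spheres is due to Sethna and Kléman [22], and their role in grain boundaries is studied in [18]. The Lorentz symmetry is exploited in [1]. What we add is the approximation of arbitrary functions, the Sobolev estimate with the same exponent in all dimensions, and the variational consequences.

## 2. Preliminaries and the $J_1$-$J_2$-$J_3$ model

### 2.1. Basic notation

Throughout, $d\ge3$ and $m=d-1$. If $\nabla v\in BV$, we write $\mathrm D^2v$ for the Hessian measure, $\nabla^2v$ for its density and $\mathrm D^j\nabla v$ for its jump part. Constants $C$ may change from line to line. We use three standard facts.

**(F1)** Let $N\subset\mathbb R^k$ be compact with $\mathcal H^{k-1}(N)=0$. If $g$ is bounded and its derivative on $\mathbb R^k\setminus N$ is a finite measure, then this measure is its derivative on $\mathbb R^k$.

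**(F2)** Up to a null set, a bounded open set $U\subset\mathbb R^m$ is a disjoint union of open, axis-parallel Whitney cubes $Q$, with $\operatorname{diam}Q\le\operatorname{dist}(Q,\partial U)\le4\operatorname{diam}Q$. For $0\le\kappa<1$, their sides satisfy
$$\sum_Q\ell(Q)^{m-\kappa}\le C\int_U\operatorname{dist}(q,\partial U)^{-\kappa}\,dq .$$

**(F3)** If $A\subset\mathbb R^m$ is convex and $0\le\kappa<1$, the integral of $\operatorname{dist}(\cdot,\partial A)^{-\kappa}$ over any ball of radius $r$ is at most $C(m,\kappa)r^{m-\kappa}$.

### 2.2. Apollonian packings

Inscribe a disc in the gap between three mutually tangent congruent discs, and repeat in every new gap. The resulting discs cover almost all of the original gap [17]. If $r_i$ are their radii, we set
$$D_A=\inf\Big\{\gamma:\sum_ir_i^\gamma<\infty\Big\}.$$
Boyd [6] proved that $1.300<D_A<1.315$. Numerically, $D_A\approx1.3057$ [19].

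### 2.3. Minkowski space

We regard graphs as subsets of $\mathbb R^{d,1}=\mathbb R^d\times\mathbb R$. We write its points as $\zeta=(\zeta^x,\zeta^t)$ and set $\langle\zeta,\eta\rangle=\zeta^x\cdot\eta^x-\zeta^t\eta^t$. The Euclidean norm is still denoted by $|\zeta|$. If $\langle e,e\rangle=1$, then
$$\mathbb H=\{\xi:\ \langle\xi,e\rangle=0,\ \langle\xi,\xi\rangle=-1,\ \xi^t<0\}$$
is a hyperbolic space of dimension $m$, with $\cosh\operatorname{dist}(\xi,\xi')=-\langle\xi,\xi'\rangle$.

The space $\mathbb H$ is isometric to the half-space $\{q\in\mathbb R^m:q_1>0\}$, in which
$$\cosh\operatorname{dist}(q,\tilde q)=1+\frac{|q-\tilde q|^2}{2q_1\tilde q_1}.$$
Under this isometry, the intersection of $\mathbb H$ with an affine hyperplane not containing $\mathbb H$ lies in a Euclidean sphere or hyperplane.

### 2.4. The lattice model

Let $\lambda_n,\delta_n\to0$ be positive, with $\varepsilon_n=\lambda_n/\sqrt{\delta_n}\to0$. For a spin field $u:\lambda_n\mathbb Z^d\to\mathbb S^1\subset\mathbb C$, set
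$$L_nu^i=\sum_{k=1}^d\big(u^{i+\lambda_ne_k}+u^{i-\lambda_ne_k}\big)-(2d-\delta_n)u^i,\qquad H_n(u,\Omega)=\frac{\lambda_n^{d-1}}{2\delta_n^{3/2}}\sum_{i\in\lambda_n\mathbb Z^d\cap\Omega}|L_nu^i|^2 .$$
Up to constants and boundary terms, this is a ferromagnetic interaction at distance $\lambda_n$ and antiferromagnetic interactions at distances $\sqrt2\lambda_n$ and $2\lambda_n$, with $J_1:J_2:J_3=(4d-2\delta_n):2:1$. For $d=2$ it is the rescaled energy of [9].

Let $\theta_k^i\in[-\pi,\pi)$ be the angle from $u^i$ to $u^{i+\lambda_ne_k}$. The chirality $\chi(u)$ is the vector field whose components on the cell $i+[0,\lambda_n)^d$ are $\chi_k^i=\frac2{\sqrt{\delta_n}}\sin(\theta_k^i/2)$.

## 3. Statement of the main results

**Theorem 3.1.** *Let $d\ge3$.*

*i) (Density) Let $\Omega\subset\subset U\subset\mathbb R^d$ be open, and let $\varphi\in W^{1,\infty}(U)$ satisfy $|\nabla\varphi|\le1-\sigma$ for some $\sigma\in(0,1)$. For every small $h>0$ there is a function $v$, belonging to $W^{2,p}(\Omega)$ for all $1<p<3-D_A$, such that*
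$$|\nabla v|=1\ \text{ a.e.},\qquad\|v-\varphi\|_{L^\infty(\Omega)}\le Ch,\qquad\|\nabla^2v\|_{L^p(\Omega)}\le C_p\,h^{-1}.$$
*Moreover, on a bounded Lipschitz domain $\Omega$, every $\varphi\in W^{1,\infty}(\Omega)$ with $|\nabla\varphi|\le1$ is a uniform limit of $W^{2,p}$ solutions defined in neighbourhoods of $\overline\Omega$.*

*ii) (Rigidity) Let $d\in\{3,4\}$, and let $v\in W^{2,2}_{\rm loc}(\Omega)$ solve $|\nabla v|=1$ a.e. Then*
$$\max_{\partial B_r(x)}|v-v(x)|=r\qquad\text{whenever }B_r(x)\subset\subset\Omega.\tag{3.1}$$
*Consequently, every locally uniform limit of such functions solves the eikonal equation a.e.*

For $\varphi\in L^1(\Omega)$, put $I(\varphi)=0$ if $\varphi\in W^{1,\infty}(\Omega)$ and $|\nabla\varphi|\le1$ a.e., and $I(\varphi)=+\infty$ otherwise. We extend $AG_\varepsilon$ by $+\infty$ outside $H^2(\Omega)$.

**Theorem 3.2.** *Let $d\ge3$, let $\Omega$ be a bounded Lipschitz domain, and let $0\le\alpha<2-D_A$.*

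*i) (liminf inequality) If $\varphi_\varepsilon\to\varphi$ in $L^1(\Omega)$, then $I(\varphi)\le\liminf_\varepsilon\varepsilon^{-\alpha}AG_\varepsilon(\varphi_\varepsilon,\Omega)$.*

*ii) (limsup inequality) If $I(\varphi)=0$, there are $\varphi_\varepsilon\in C^\infty(\overline\Omega)$ with $|\nabla\varphi_\varepsilon|\le1$ such that $\varphi_\varepsilon\to\varphi$ uniformly and $\varepsilon^{-\alpha}AG_\varepsilon(\varphi_\varepsilon,\Omega)\to0$.*

*iii) (Boundary conditions) Let $\Omega$ be of class $C^2$. If $I(\varphi)=0$ and $\varphi=0$ on $\partial\Omega$, there are $\varphi_\varepsilon\in C^2(\overline\Omega)$, each equal to $\operatorname{dist}(\cdot,\partial\Omega)$ near $\partial\Omega$, such that $\varphi_\varepsilon\to\varphi$ uniformly and $AG_\varepsilon(\varphi_\varepsilon,\Omega)\to0$.*

**Theorem 3.3.** *Let $d\ge3$, and let $\Omega$ be a bounded, simply connected Lipschitz domain.*

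*i) If $\sup_nH_n(u_n,\Omega)<\infty$, then $\chi(u_n)$ is bounded in $L^4_{\rm loc}(\Omega)$, and every weak limit $\chi$ is curl-free with $|\chi|\le1$.*

*ii) Assume, as for the upper bound in [9], that $\delta_n^{5/2}/\lambda_n\to0$. For every curl-free $\chi$ with $|\chi|\le1$ there are $u_n$ such that $\chi(u_n)\overset*\rightharpoonup\chi$ in $L^\infty(\Omega)$ and $H_n(u_n,\Omega)\to0$.*

**Remark 3.4 (Failure of compactness).** Take $\varphi=0$ in Theorem 3.2-ii) or iii). Then $\nabla\varphi_\varepsilon\rightharpoonup0$, while $|\nabla\varphi_\varepsilon|\to1$ in $L^2$. Hence no subsequence of the gradients converges strongly in $L^1_{\rm loc}$, although the energy tends to zero. The same happens for $\chi=0$ in Theorem 3.3.

**Remark 3.5 (Strong topologies).** If $|\nabla\varphi|=1$ a.e., the gradients in Theorem 3.2-ii) converge weakly and their norms converge. They therefore converge strongly in every $L^q$ with $q<\infty$. So the $\Gamma$-limit in the strong $W^{1,q}$ topology is zero on all Lipschitz solutions of the eikonal equation, and $+\infty$ elsewhere. Theorem 3.2 also holds with $|\Delta\varphi|^2$ in place of $|\nabla^2\varphi|^2$, since part i) uses only the potential term.

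**Remark 3.6 (What is not decided).** A bound on $\varepsilon^{-1}AG_\varepsilon$ controls the Hessian in $L^2$ and restores compactness. The critical value of $\alpha$ therefore lies in $[2-D_A,1]$. For $d=3,4$, the critical Sobolev exponent for density lies in $[3-D_A,2]$. We do not determine either value. By Theorem 3.2-iii), the minimal energy with $\varphi=0$ and $\partial_\nu\varphi=-1$ on $\partial\Omega$ tends to zero on every bounded $C^2$ domain. We do not identify the limit of the exact minimizers.

## 4. Proof of density

In this section $1<p<3-D_A$; in particular $p<2$. None of the constructions depends on $p$.

### 4.1. Packing by capsules

Write $q=(q',q'')\in\mathbb R^2\times\mathbb R^{m-2}$. A *capsule* of radius $r$ is a set
$$K=\{q:\ |q'-c|^2+\operatorname{dist}(q'',T)^2<r^2\},\tag{4.1}$$
where $c\in\mathbb R^2$ and $T\subset\mathbb R^{m-2}$ is a closed cube. For $m=2$ it is a disc. Using capsules in place of balls lets us keep the planar exponent $D_A$ in all dimensions.

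**Lemma 4.1.** *The cube $(0,1)^m$ contains disjoint capsules $K_i$, of radii $r_i$, which cover almost all of it and satisfy $\sum_i|K_i|r_i^{1-p}<\infty$.*

*Proof.* Put $\kappa=2-D_A<1$. Take the hexagonal packing of the plane by discs of small radius $s$, and fill each gap with an Apollonian packing. Let $B$ be one of the resulting discs, with radius $r\le s$.

Suppose first that $B\subset(0,1)^2$. In the prism $B\times(0,1)^{m-2}$ we place the capsule with $T=[r,1-r]^{m-2}$. Let $U_B$ be the prism minus the closed capsule; it is empty if $m=2$. The set $U_B$ is covered by $Cr^{3-m}$ balls of radius $r$, and its boundary lies in the boundaries of two convex sets. By (F3),
$$\int_{U_B}\operatorname{dist}(q,\partial U_B)^{-\kappa}\,dq\le Cr^{3-\kappa}.$$
Since $\sum r^2\le1$, these integrals add up to at most $Cs^{1-\kappa}$.

Suppose next that $B$ meets the boundary of the square. Set $U_B=(B\cap(0,1)^2)\times(0,1)^{m-2}$. This set is convex, and the same integral is at most $Cr^{2-\kappa}$. At most $C/t$ such discs have radius in $(t/2,t]$. Summing over dyadic $t\le s$ gives again $Cs^{1-\kappa}$.

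By (F2), we can fix $s$ so that the Whitney cubes of all the sets $U_B$ satisfy $\sum\ell(Q)^{m-\kappa}\le1/2$. Repeat the construction, scaled, in each of these cubes, and iterate. The cubes left after $k$ steps satisfy
$$\sum\ell(Q)^{m-\kappa'}\le2^{-k}\qquad\text{for all }0\le\kappa'\le\kappa .$$
With $\kappa'=0$, this shows that the capsules cover almost everything. With $\kappa'=p-1$, it bounds $\sum_i|K_i|r_i^{1-p}$ by twice the contribution of the first step. That contribution is at most $\pi\sum_{B\subset(0,1)^2}r^{3-p}$, which is finite because $3-p>D_A$. ∎

In the next lemma, derivatives and Lipschitz constants refer to the hyperbolic metric.

**Lemma 4.2.** *Let $O$ be an open subset of the half-space, contained in the hyperbolic ball of radius $L$ about $(1,0,\dots,0)$. Assume that $\partial O$ is covered by at most $L$ Euclidean spheres or hyperplanes. Then there is a $1$-Lipschitz function $\rho$ with values in $[0,1]$, vanishing outside $O$, such that $\rho>0$ and $|\nabla\rho|=1$ a.e. in $O$. Moreover $\cosh\rho\in W^{2,p}_{\rm loc}$, and*
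$$\int_O\big(1+|\nabla^2\cosh\rho|\big)^p\rho^{1-p}\le C(d,L,p).\tag{4.2}$$

*Proof.* On the given ball, the hyperbolic and Euclidean metrics are comparable. Apply Lemma 4.1 in each Whitney cube of $O$. By (F2) and (F3), the resulting capsules satisfy
$$\sum_i|K_i|r_i^{1-p}\le C.\tag{4.3}$$

Consider one capsule $K$, written as in (4.1). The Whitney condition gives $r\le c_1/2$. Put $\hat c=(\sqrt{c_1^2-r^2},c_2)$ and $R=\operatorname{artanh}(r/c_1)$. Then $R<1$, and $R$ is comparable to $r$. Let $f$ be the hyperbolic distance from the core $\{\hat c\}\times T$. We have
$$\cosh f=1+\frac{|q'-\hat c|^2+\operatorname{dist}(q'',T)^2}{2q_1\hat c_1},\qquad\cosh R-\cosh f=\frac{r^2-|q'-c|^2-\operatorname{dist}(q'',T)^2}{2q_1\hat c_1}.$$
The first formula bounds $\cosh f$ in $C^{1,1}$ on $K$. Hence $|\nabla f|=1$ and $|\nabla^2f|\le C/f$ a.e. in $K$. The second formula shows that $K=\{f<R\}$, and that $\rho_K=(R-f)^+$ is at least $1/C$ times the Euclidean distance to $\partial K$ in $K$.

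The field $\nabla\cosh\rho_K=-\sinh(\rho_K)\nabla f$ is bounded and vanishes outside $K$. It is locally Lipschitz away from the core, which has codimension two. In $K$,
$$1+|\nabla^2\cosh\rho_K|\le C(1+\rho_K/f)=CR/f .$$
At each point of $K$, either $f\ge R/2$ or $\rho_K\ge R/2$. Therefore
$$(R/f)^p\rho_K^{1-p}\le C\operatorname{dist}(q,\partial K)^{1-p}+Cr\,|q'-\hat c|^{-p}.$$
Cover $K$ by $C|K|r^{-m}$ balls of radius $r$. By (F3) and $p<2$, the integral of the right-hand side over $K$ is at most $C|K|r^{1-p}$. In particular $\cosh\rho_K\in W^{2,p}_{\rm loc}$, by (F1).

Set $\rho=\sum_i\rho_{K_i}=\sup_i\rho_{K_i}$. By (4.3) and $\rho^{1-p}\ge1$, the series $\cosh\rho-1=\sum_i(\cosh\rho_{K_i}-1)$ converges in $W^{2,p}$, and (4.2) holds. ∎

### 4.2. Removing the wall between two cones

Let $z_\pm=(y_\pm,a_\pm)\in\mathbb R^{d,1}$ satisfy $|a_+-a_-|<|y_+-y_-|$, and set
$$\psi_0(x)=\max\{a_+-|x-y_+|,\ a_--|x-y_-|\}.$$
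The two cones agree on a smooth hypersurface $\Gamma$, the wall. A *section* is a proper subset of $\Gamma$ defined by an affine equation in $(x,\psi_0(x))$. For a relatively open set $F\subset\Gamma$, the *spindle* over $F$ is
$$S(F)=\{(1-t)x+ty:\ x\in F,\ y\in\{y_+,y_-\},\ 0\le t<1\}.$$

**Lemma 4.3.** *Assume that $\langle z_+-z_-,z_+-z_-\rangle\ge h^2/L$, that $F\subset B_{Lh}(y_+)\cap B_{Lh}(y_-)$, and that the relative boundary $\partial F$ is covered by at most $L$ sections. Then there is a Lipschitz function $w$, vanishing outside $S(F)$, such that $|\nabla(\psi_0+w)|=1$ a.e. and*
$$\mathrm D^2w=G\,dx-\mathrm D^j\nabla\psi_0\llcorner F,\qquad\int|G|^p\,dx\le C(d,L,p)\,h^{d-p}.\tag{4.4}$$

*Proof.* *Step 1. (Normalization.)* We may assume that $F\ne\emptyset$. Translate, and dilate by a factor comparable to $1/h$, so that $z_\pm=\pm e$ with $\langle e,e\rangle=1$ and $|e|\le C$.

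The graphs of the two cones are the past light cones of $\pm e$. They intersect exactly in $\mathbb H$, so $\mathbb H$ is the graph of $\psi_0$ over $\Gamma$. Let $O\subset\mathbb H$ be the part over $F$. Since $|\xi|\le C$ on $O$, a Lorentz transformation of bounded norm takes $e$ and a point of $O$ to standard position. All comparisons of norms near $O$ therefore have constants depending only on $d$ and $L$. By Subsection 2.3, Lemma 4.2 applies to $O$ and gives a function $\rho$ on $\mathbb H$.

*Step 2. (The new graph.)* For $(\xi,b)\in\mathbb H\times[-1,1]$ define
$$g=\sqrt{\sinh^2\rho(\xi)+b^2},\qquad\tau=\cosh\rho-g=\frac{1-b^2}{\cosh\rho+g},\qquad\Psi(\xi,b)=\tau\xi+be .$$
Let $X=\Psi^x$. Denote by $\Psi_0$ and $X_0$ the same maps with $\rho$ replaced by $0$. Then $\Psi_0=(1-|b|)\xi+be$ takes values in the graph of $\psi_0$, and $X_0(O\times(-1,1))=S(F)$.

We have $\tau^2-2\tau\cosh\rho+1=b^2$ and $0\le\tau\cosh\rho\le1$. Hence the vector $P=(\tau\sinh\rho,b)\in\mathbb R^2$ has length $1-\tau\cosh\rho$. Take two parameter points, indexed by $1$ and $2$. Since $\rho$ is $1$-Lipschitz,
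$$\begin{aligned}\langle\Psi_1-\Psi_2,\Psi_1-\Psi_2\rangle&\ge-\tau_1^2-\tau_2^2+2\tau_1\tau_2\cosh(\rho_1-\rho_2)+(b_1-b_2)^2\\&=|P_1-P_2|^2-(|P_1|-|P_2|)^2\ge0 .\end{aligned}\tag{4.5}$$
So the image of $\Psi$ is the graph of a $1$-Lipschitz function $\psi$.

For $|b|<1$ we have $\tau>0$, and $\Psi$ is injective there. By (4.5), $X$ is injective on $\mathbb H\times(-1,1)$ and omits $y_\pm$ there. It is an open map on this set, by invariance of domain. The same holds for $X_0$.

The maps $X$ and $X_0$ agree on the boundary of $O\times(-1,1)$. For each of them, the image of $O\times(-1,1)$ is the set of points where the Brouwer degree is nonzero. The degree depends only on the boundary values, so
$$X(O\times(-1,1))=S(F),\qquad\psi=\psi_0\ \text{ on }\partial S(F).$$
We set $\psi=\psi_0$ outside $S(F)$; this agrees with the definition above for $\xi\notin O$. Then $\psi$ is $1$-Lipschitz on $\mathbb R^d$. Put $w=\psi-\psi_0$.

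*Step 3. (The eikonal equation.)* Regard $V=\nabla\cosh\rho\in T_\xi\mathbb H$ as a vector of $\mathbb R^{d,1}$. It satisfies $\langle V,V\rangle=\sinh^2\rho$ a.e. For $Z\in T_\xi\mathbb H$,
$$\partial_b\Psi=e-\frac bg\,\xi,\qquad\partial_Z\Psi=\tau\Big(Z-\frac{\langle V,Z\rangle}g\,\xi\Big).\tag{4.6}$$
In particular $|\partial_b\tau|\le1$ and $|\nabla_\xi\tau|\le\tau$. Thus, for nearby parameter points with $\xi$ in a bounded neighbourhood of $O$, the length $|\Psi_1-\Psi_2|$ is comparable to their distance in the metric $\tau^2d\xi^2+db^2$. By (4.5),
$$|X_1-X_2|\le|\Psi_1-\Psi_2|\le\sqrt2\,|X_1-X_2| .$$
Hence $X$ is locally bi-Lipschitz for that metric, with uniform constants.

Define
$$\nu=-\xi+\frac{V+be}g .$$
Then $\langle\nu,\nu\rangle=0$, and $\nu$ is orthogonal to both vectors in (4.6). Moreover $\langle\nu,\xi\rangle=1$ and $|\nu|\le C$, so $|\nu^t|\ge1/C$. The tangent vectors to the graph have the form $(k,\nabla\psi\cdot k)$ with $k\in\mathbb R^d$. We conclude that
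$$\nabla\psi\circ X=\nu^x/\nu^t\quad\text{a.e.}\tag{4.7}$$
Since $\nu$ is null, $|\nabla\psi|=1$ a.e.

*Step 4. (The Hessian.)* Replace $g$ by $\sqrt{g^2+1/j}$ in the definition of $\nu$. The resulting maps are in $W^{1,p}_{\rm loc}$ and converge to $\nu$ boundedly a.e. as $j\to\infty$. In the product metric, their derivatives are bounded by $CA$, where
$$A=\frac{1+|\nabla^2\cosh\rho|}g .$$
The function $A$ belongs to $L^p_{\rm loc}(\{b\ne0\})$. Since $\int_{-1}^1g^{-p}\,db\le C\rho^{1-p}$, estimate (4.2) also gives $\int_O\int_{-1}^1A^p\le C$. Therefore $\nu$ is of class $W^{1,p}$ on $O\times(-1,1)$, and locally on $\{b\neq0\}$.

By (4.7), $\psi$ is locally $W^{2,p}$ outside $(\Gamma\setminus F)\cup\{y_\pm\}$. Changing variables, and using $\tau\le1$ and $p<d-1$, we get
$$\int_{S(F)}|\nabla^2\psi|^p\,dx\le C\int_O\int_{-1}^1\tau^{d-1-p}A^p\,db\,d\xi\le C .$$
The same bound holds for $\nabla^2\psi_0$, which is at most $C/\min_\pm|x-y_\pm|$.

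Let $G=\nabla^2\psi-\nabla^2\psi_0$; it vanishes a.e. outside $S(F)$. Near points of $\Gamma\setminus\overline F$ we have $w=0$. So (4.4) holds outside the compact, $\mathcal H^{d-1}$-null set $\partial F\cup\{y_\pm\}$. By (F1), it holds on $\mathbb R^d$. ∎

### 4.3. Envelopes of cones

Let $Y\subset\mathbb R^d$ be a finite set of *sites*, with mutual distances at least $h$. Let $a_y$ be heights with $|a_y-a_{y'}|\le(1-\sigma)|y-y'|$, and set
$$v_0(x)=\max_{y\in Y}\,(a_y-|x-y|).$$
A site is *active* at $x$ if it attains this maximum. If $y$ is active and $y'$ is a nearest site, then $|x-y|-|x-y'|\le(1-\sigma)(|x-y|+|x-y'|)$. Hence
$$|x-y|\le\frac2\sigma\operatorname{dist}(x,Y)\qquad\text{for every site $y$ active at }x.\tag{4.8}$$

**Proposition 4.4.** *For every $M\ge1$ there is a Lipschitz function $v$ on $\mathbb R^d$ with $|\nabla v|=1$ a.e., such that $|v-v_0|\le Ch$ and $v=v_0$ where $\operatorname{dist}(\cdot,Y)\ge Ch$. Moreover,*
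$$|\mathrm D^2v|\le G\,dx+|\mathrm D^2v_0|\llcorner\{\operatorname{dist}(\cdot,Y)\ge Mh\},\qquad\int G^p\,dx\le Ch^{d-p}\,\#Y.\tag{4.9}$$
*Here $C$ depends only on $d,\sigma,M,p$.*

*Proof.* *Step 1. (The faces.)* For two sites $y\ne y'$, let $F_{yy'}$ be the set of points $x$ at which exactly these two sites are active and
$$|x-y|+|x-y'|<4Mh/\sigma.\tag{4.10}$$
It is relatively open in the wall of the two cones. At a point of its relative boundary, either equality holds in (4.10) or a third site is active.

The first condition defines a section, because on the wall the left-hand side of (4.10) equals $a_y+a_{y'}-2\psi_0(x)$. For the second, let $z\in\mathbb R^{d,1}$ be the vertex of the third cone. In the normalization of Lemma 4.3, the condition implies $2\langle\xi,z\rangle=\langle z,z\rangle-1$. This equation holds on all of $\mathbb H$ only if $z=\pm e$, so it also defines a section. In particular, the points with three or more active sites form an $\mathcal H^{d-1}$-null set.

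By (4.8), at most $C$ third sites occur for a given pair. Also $|y-y'|^2-(a_y-a_{y'})^2\ge\sigma h^2$. So Lemma 4.3 applies with $L=L(d,\sigma,M)$ and gives functions $w_{yy'}$ and $G_{yy'}$. We fix these choices so that they depend only on the two cones and on $F_{yy'}$. Summing over unordered pairs, we define
$$v=v_0+\sum w_{yy'} .$$
At most $C\,\#Y$ terms are nonzero.

*Step 2. (The spindles are disjoint.)* Suppose that $y$ is active at $x$. Its cone grows at unit speed along $[x,y]$, so $y$ stays active on this segment.

No other site $y''$ is active at a point of $(x,y]$. Otherwise its cone would also be active at $x$ and grow at unit speed in the same direction. This would give $|a_y-a_{y''}|=|y-y''|$, which is excluded.

Now take a point of $S(F_{yy'})\setminus F_{yy'}$. It has a unique active site, say $y$. It also determines its base point in $F_{yy'}$: this is the first point, on the half-line from $y$ through it, at which a second site is active. Hence the spindles are disjoint, and on each of them $v_0$ equals the corresponding $\psi_0$. It follows that $|\nabla v|=1$ a.e. The claims about $v-v_0$ hold because each spindle lies within distance $Ch$ of a site and each $w_{yy'}$ is $2$-Lipschitz.

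*Step 3. (The Hessian.)* Near a site, $v_0$ is a single cone. Elsewhere it is locally a maximum of finitely many smooth functions. So $\mathrm D^2v_0$ consists of a density bounded by $C/\operatorname{dist}(\cdot,Y)$ and a jump part, carried by the points with exactly two active sites.

By (4.8), all such points with $\operatorname{dist}(\cdot,Y)<Mh$ belong to the faces $F_{yy'}$. There the jumps are cancelled by (4.4). Thus (4.9) holds with
$$G=\sum|G_{yy'}|+|\nabla^2v_0|\,\mathbf 1_{\{\operatorname{dist}(\cdot,Y)<Mh\}} .\qquad∎$$

### 4.4. Proof of Theorem 3.1-i)

Choose $r>0$ such that $B_{2r}(x_0)\subset U$ for all $x_0\in\overline\Omega$. Apply Proposition 4.4 with $Y=h\mathbb Z^d\cap B_{2r}(x_0)$, $a_y=\varphi(y)$ and $M=d$. For small $h$, on $B_r(x_0)$ we have $\operatorname{dist}(\cdot,Y)<Mh$ and $\varphi-Ch\le v_0\le\varphi$. Hence $v\in W^{2,p}(B_r(x_0))$, with
$$|v-\varphi|\le Ch,\qquad\int_{B_r(x_0)}|\nabla^2v|^p\le Ch^{-p}.$$
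By (4.8) and our choice of the $w_{yy'}$, the value of $v$ at $x\in B_r(x_0)$ depends only on the sites within distance $Ch$ of $x$. For small $h$, the functions obtained from different $x_0$ therefore agree on overlaps. A finite covering of $\overline\Omega$ proves the first assertion.

Now let $\Omega$ be Lipschitz and $|\nabla\varphi|\le1$. There is a smooth, compactly supported vector field $Z$ such that $x+tZ(x)\in\Omega$ for all $x\in\overline\Omega$ and all small $t>0$. The function $(1-\sqrt t)\,\varphi(x+tZ(x))$ is defined near $\overline\Omega$, and its gradient is at most $(1-\sqrt t)(1+Ct)<1$. It converges uniformly to $\varphi$ as $t\to0$. Apply the first assertion to it on a neighbourhood of $\overline\Omega$. ∎

## 5. Proof of the $\Gamma$-convergence

### 5.1. The liminf inequality

If $\varepsilon^{-\alpha}AG_\varepsilon(\varphi_\varepsilon,\Omega)$ is bounded along a subsequence, then $|\nabla\varphi_\varepsilon|^2\to1$ in $L^2$ along it. Hence $\nabla\varphi_\varepsilon\rightharpoonup\nabla\varphi$ in $L^4$, and $|\nabla\varphi|\le1$ by convexity. This proves Theorem 3.2-i).

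### 5.2. The limsup inequality

Let $\eta\ge0$ be a radial mollifier supported in $B_1$. Let $|\nabla v|=1$ a.e., with $\nabla v\in BV_{\rm loc}$. Set
$$v_\varepsilon=v*\eta_\varepsilon,\qquad\omega_\varepsilon(x)=\min\{1,\ \varepsilon^{1-d}|\mathrm D^2v|(B_\varepsilon(x))\}.$$

**Lemma 5.1.** *We have $|\nabla v_\varepsilon|\le1$ and*
$$1-|\nabla v_\varepsilon|^2+\varepsilon|\nabla^2v_\varepsilon|\le C\omega_\varepsilon.\tag{5.1}$$
*If $|\mathrm D^2v|\le G\,dx+\mu$ and $1\le p\le2$, then*
$$AG_\varepsilon(v_\varepsilon,\Omega)\le\frac C\varepsilon\int_\Omega\omega_\varepsilon^2\le C\varepsilon^{p-1}\int_{\Omega+B_\varepsilon}G^p+\frac C\varepsilon\int_\Omega\big(\varepsilon^{1-d}\mu(B_\varepsilon(x))\big)^2dx.\tag{5.2}$$

*Proof.* By Poincaré's inequality, the mean oscillation of $\nabla v$ on $B_\varepsilon(x)$ is at most $C\omega_\varepsilon(x)$. This controls $\varepsilon|\nabla^2v_\varepsilon(x)|$, because $\nabla\eta$ has mean zero. It also controls
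$$1-|\nabla v_\varepsilon(x)|\le\int\eta_\varepsilon(x-y)\,|\nabla v(y)-\nabla v_\varepsilon(x)|\,dy .$$
For (5.2), apply $\min\{1,t\}^2\le t^p$ and Jensen's inequality to the contribution of $G$. ∎

Choose $p$ with $1+\alpha<p<3-D_A$. If $v$ is a $W^{2,p}$ solution near $\overline\Omega$, then (5.2) with $\mu=0$ gives $\varepsilon^{-\alpha}AG_\varepsilon(v_\varepsilon,\Omega)\to0$. Theorem 3.1-i) and a diagonal argument prove Theorem 3.2-ii).

### 5.3. Boundary conditions

*Step 1. (Choice of the sites.)* Let $d_\Omega$ be the signed distance from $\partial\Omega$, positive in $\Omega$. Fix $\sigma\in(0,1)$ so small that $\{|d_\Omega|\le2\sigma\}$ lies in a tubular neighbourhood in which $d_\Omega$ is $C^2$. Extend $\varphi$ by zero and put
$$\varphi^\sigma=(1-\sigma)\operatorname{sign}(\varphi)\,(|\varphi|-\sigma)^+ .$$
This function is $(1-\sigma)$-Lipschitz on $\mathbb R^d$, and $|\varphi^\sigma|\le(d_\Omega-\sigma)^+$.

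Let $h=\varepsilon^{3/10}$. Choose a maximal $h$-separated subset of $\{d_\Omega=\sigma\}$, and enlarge it to a maximal $h$-separated subset $Y$ of $\{d_\Omega\ge\sigma\}$. Set $a_y=\sigma+\varphi^\sigma(y)$, so that $a_y\le d_\Omega(y)$ and $v_0\le d_\Omega$.

Fix $M\ge100$, and let $v$ be given by Proposition 4.4. Below, $C$ may depend on $\Omega$ and $\sigma$, but not on $M$. As $\varepsilon\to0$, both $v_0$ and $v$ converge uniformly in $\Omega$ to $\min\{d_\Omega,\sigma\}+\varphi^\sigma$.

*Step 2. (The remaining walls are weak.)* Write $s(x)=\sigma-d_\Omega(x)$. If $0<s(x)<2\sigma$, the point $\hat x=x+s\nabla d_\Omega(x)$ lies on $\{d_\Omega=\sigma\}$, within distance $h$ of a site $y$ on that hypersurface. Since $|(y-\hat x)\cdot\nabla d_\Omega(x)|\le Ch^2$, we get $|x-y|^2\le s^2+Ch^2$. Therefore
$$s\le\operatorname{dist}(x,Y)\le s+h,\qquad0\le d_\Omega-v_0\le Ch^2/s.\tag{5.3}$$

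Let $x\in\Omega$ with $s=s(x)\ge8h$. On $B_{s/2}(x)$, the function $f=v_0-d_\Omega$ satisfies $|f|\le Ch^2/s$ and $\mathrm D^2f\ge-(C/s)\,\mathrm{Id}$. Semiconvexity, applied to increments of length $h$, gives
$$|\nabla f|\le Ch/s\quad\text{on }B_{s/4}(x).\tag{5.4}$$
Test the trace of the nonnegative measure $\mathrm D^2f+(C/s)\,\mathrm{Id}$ with a cut-off function, and use (5.4). We obtain
$$|\mathrm D^2v_0|(B_r(x))\le Cr^{d-1}\,\frac{h+r}s\qquad\text{for }r\le s/8.\tag{5.5}$$

Let $\mu$ be the last measure in (4.9), and put $k(x)=\varepsilon^{1-d}\mu(B_\varepsilon(x))$. In $\Omega$, the function $k$ vanishes unless $s(x)\ge Mh/2$. For $t\ge Mh/2$, consider the shell $A_t=\Omega\cap\{t\le s<2t\}$.

By (5.5) and $\varepsilon\le h$, we have $k\le Ch/t$ on $A_t$. The set $A_t+B_\varepsilon$ is covered by $Ct^{1-d}$ balls of radius $t/8$ centred in $A_t$. So (5.5) also gives $\int_{A_t}k\le C\varepsilon\,\mu(A_t+B_\varepsilon)\le C\varepsilon$. Summing over dyadic $t$,
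$$\frac1\varepsilon\int_\Omega k^2\le C\sum_t\frac ht\le\frac CM .$$
Now use (5.2) with $p=3/2<3-D_A$. Since $\#Y\le Ch^{-d}$,
$$AG_\varepsilon(v_\varepsilon,\Omega)\le C_M\,\varepsilon^{1/2}h^{-3/2}+\frac CM=C_M\,\varepsilon^{1/20}+\frac CM.\tag{5.6}$$

*Step 3. (Matching the boundary values.)* Let $\vartheta$ be a smooth cut-off function, equal to $0$ on $\{d_\Omega\le\sigma/4\}$ and to $1$ on $\{d_\Omega\ge\sigma/2\}$. Set
$$\varphi_\varepsilon=(1-\vartheta)d_\Omega+\vartheta v_\varepsilon .$$
For small $\varepsilon$ we have $v=v_0$ near the transition region. There, (5.3) and (5.4) give $|v_\varepsilon-d_\Omega|\le Ch^2$ and $|\nabla(v_\varepsilon-d_\Omega)|\le Ch$. Hence, in that region,
$$1-|\nabla\varphi_\varepsilon|^2=\vartheta\,(1-|\nabla v_\varepsilon|^2)+O(h^2),\qquad|\nabla^2\varphi_\varepsilon|\le|\nabla^2v_\varepsilon|+C .$$
Since $h^4/\varepsilon=\varepsilon^{1/5}\to0$, estimate (5.6) gives $\limsup_\varepsilon AG_\varepsilon(\varphi_\varepsilon,\Omega)\le C/M$. Let $M\to\infty$ and then $\sigma\to0$. A diagonal argument proves Theorem 3.2-iii). ∎

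## 6. Proof of the discrete-to-continuum limit

We prove Theorem 3.3, omitting the index $n$.

*Step 1. (The constraints.)* This step follows the counting argument of [9, Section 2]. We have
$$\operatorname{Re}\big(\overline{u^i}\,Lu^i\big)=\delta\Big(1-\frac12\sum_k\big((\chi_k^i)^2+(\chi_k^{i-\lambda e_k})^2\big)\Big).\tag{6.1}$$
If the energy is bounded, the expression in the outer parentheses is $O(\sqrt\varepsilon)$ in $L^2_{\rm loc}$. This gives the $L^4_{\rm loc}$ bound. By weak lower semicontinuity, it also gives $|\chi|\le1$ for every weak limit.

If $|\theta_k^i|\ge\pi/2$, then (6.1) is at most $\delta-1$. This can happen at no more than $C\delta^{3/2}\lambda^{1-d}$ points. The oriented sum of the angles around a plaquette is a multiple of $2\pi$, and it is zero if all four angles have modulus less than $\pi/2$. Hence the discrete curl of $\theta/\sqrt\delta$ is $O(\delta)$ in $L^1_{\rm loc}$. Since $|\chi(u)-\theta/\sqrt\delta|\le C\delta|\chi(u)|^3$, every weak limit is curl-free.

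*Step 2. (Recovery sequences.)* Write $\chi=\nabla\varphi$. Fix a $W^{2,p}$ solution $v$ near $\overline\Omega$, with $p=3/2$. Near $\overline\Omega$, set $u^i=\exp(\iota v_\varepsilon(i)/\varepsilon)$, where $\iota^2=-1$.

Let $x$ belong to the cell of $i$. Since $\lambda\ll\varepsilon$ and $\lambda^2/\varepsilon^2=\delta$, Taylor's formula and (5.1) give
$$\frac{v_\varepsilon(i\pm\lambda e_k)-v_\varepsilon(i)}\varepsilon=\pm\sqrt\delta\,\partial_kv_\varepsilon(i)+O\big(\delta\,\omega_{2\varepsilon}(x)\big).$$
It follows that $\chi(u)=\nabla v_\varepsilon+O(\sqrt\delta)$, and that
$$|Lu^i|\le\Big|\delta+\sum_k\big(2\cos(\sqrt\delta\,\partial_kv_\varepsilon(i))-2\big)\Big|+C\delta\,\omega_{2\varepsilon}(x)\le C\delta\big(\omega_{2\varepsilon}(x)+\delta\big).$$
By (5.2),
$$H(u,\Omega)\le C\varepsilon^{p-1}\|\nabla^2v\|_{L^p}^p+C\frac{\delta^2}\varepsilon .$$
This tends to zero, because $\delta^2/\varepsilon=\delta^{5/2}/\lambda$. By Theorem 3.1-i) we may let $v\to\varphi$ uniformly, and a diagonal argument concludes the proof. ∎

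## 7. Proof of rigidity

We prove Theorem 3.1-ii). Fix concentric balls $B\subset\subset B'\subset\subset\Omega$; then $v$ is $1$-Lipschitz on $B'$. A *ray* is a maximal open segment in $B$ along which $v$ grows at unit speed.

*Step 1. (Coordinates along rays.)* We use the decomposition known from Monge's transport problem [8]. Suppose that the ray through $x$ has direction $\nu$ and extends a distance $\ell$ on both sides of $x$. Comparison with the cones at $x\pm\ell\nu$ gives
$$|v(z)-v(x)-\nu\cdot(z-x)|\le\frac{|z-x|^2}{2\ell}\qquad\text{for }z\in B' .$$
So $\nabla v(x)=\nu$, distinct rays are disjoint, and $\nabla v$ is Lipschitz on the set of such points $x$.

Every ray crosses some rational coordinate hyperplane transversally. The rays therefore split into countably many Borel families of the form
$$y+s\nabla v(y),\qquad y\in A,\quad a(y)<s<b(y).$$
Here $A$ lies in a hyperplane, and $\nabla v|_A$ is Lipschitz and transversal to it. By the area formula, Lebesgue measure on such a family is $J_y(s)\,ds\,dy$. The Jacobian $J_y$ is the modulus of a nonzero polynomial of degree at most $d-1$.

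*Step 2. (Localizing the divergence.)* Let $T=\vartheta\nabla v$, where $\vartheta\in C_c^\infty(B')$ is nonnegative and equal to $1$ on $B$. Both $T$ and $\operatorname{div}T$ are integrable. If $0\le f\le1$ and $\operatorname{div}(fT)=0$, then testing with $v$ gives $fT=0$.

For a field with these properties, Smirnov's theorem [23, Theorem C] provides a finite measure $\pi$ on oriented rectifiable arcs $\gamma$, with unit tangents $t_\gamma$, such that
$$T\,dx=\int t_\gamma\,\mathcal H^1\llcorner\gamma\;d\pi,\qquad|T|\,dx=\int\mathcal H^1\llcorner\gamma\;d\pi .$$
The initial and final points of the arcs have distributions $(\operatorname{div}T)^+dx$ and $(\operatorname{div}T)^-dx$.

Along $\pi$-a.e. arc we have $t_\gamma=\nabla v$, so $v$ grows at unit speed and the arc is a segment. Hence the rays cover almost all of $B$. The endpoints have absolutely continuous distributions, so those in $B$ also lie on rays. At such an endpoint, $v$ is differentiable with gradient $t_\gamma$. Thus, for $\pi$-a.e. closed arc $\gamma$, the set $\gamma\cap B$ is contained in a single ray. Restricting $\pi$, we obtain
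$$\operatorname{div}(\mathbf 1_E\nabla v)=\mathbf 1_E\,\Delta v\quad\text{in }B\tag{7.1}$$
for every Borel union $E$ of rays.

*Step 3. (Conclusion.)* Apply (7.1) to the rays through arbitrary Borel subsets of $A$, and to a countable dense set of test functions. For a.e. $y\in A$ we get
$$\int_{a(y)}^{b(y)}(\partial_s\zeta+\zeta\,\Delta v)\,J_y\,ds=0\qquad\text{for all }\zeta\in C_c^1(B).$$
Hence $J_y'=J_y\Delta v$, and $J_y$ vanishes at each end of the ray that lies in $B$. Since $\Delta v\in L^2(B)$, for a.e. $y$ we also have
$$\int_{a(y)}^{b(y)}\frac{(J_y')^2}{J_y}\,ds<\infty .$$
So a zero of $J_y$ at an end has multiplicity at least two. The degree is at most $d-1\le3$, and therefore at least one end lies on $\partial B$.

We have shown that, for a.e. $x\in B$, there is $z\in\partial B$ with $|v(z)-v(x)|=|z-x|$. By continuity this also holds at the centre of $B$, which is (3.1). Finally, (3.1) is preserved by locally uniform limits, and it forces a unit gradient at every point of differentiability. ∎

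This result may be compared with the rigidity theorem of Caffarelli and Crandall [7], which concerns solutions that are differentiable outside an $\mathcal H^1$-null set.
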